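\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{GAT}{Generic Algebraicity Theorem}
\newtheorem*{FGT}{Four-Group Theorem}
\newtheorem*{GenT}{Generation Theorem}
\newtheorem*{status}{Status}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{hypothesis}{Hypothesis}
\newtheorem{scase}{Case}[section]

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Gtwo}{\mathrm{G}_2}

\title[Generic algebraicity]{The generic algebraicity conjecture for\\ groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

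\begin{document}

\begin{abstract}
We prove that a simple $K^*$-group of finite Morley rank and odd type is algebraic as soon as its 2-rank is at least three, as conjectured by Burdges and Cherlin. This removes the normality hypothesis from the trichotomy theorem of Borovik and Burdges. The last obstacle was an exotic configuration resembling $\Gtwo$ in characteristic three, which we eliminate by means of an element of order seven. In 2-rank two, and with no inductive hypothesis, we show that a simple group of odd type and Pr\"ufer rank one in which a four-group has finite centralizer is $\PSL_2$. This eliminates the minimal simple configuration $\mathrm{CiBo}_2$.
\end{abstract}

\maketitle

The Cherlin--Zilber conjecture predicts that every infinite simple group of finite Morley rank is algebraic. It is a theorem in even and mixed type \cite{ABC}, and a connected group of degenerate type has no involutions \cite{BBC}. For groups with involutions this leaves \emph{odd type}, where the connected component $S^\circ$ of a Sylow 2-subgroup $S$ is a nontrivial 2-torus. A counterexample of least rank is a \emph{$K^*$-group}: its proper infinite definable simple sections are algebraic.

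The size of $S$ is measured by the 2-rank, the normal 2-rank and the Pr\"ufer 2-rank, which satisfy $m(G)\ge n(G)\ge\pr(G)$. A simple $K^*$-group of odd type is algebraic if $\pr(G)\ge3$ \cite{Bu09,BBN,BCJ}. The trichotomy theorem of Borovik and Burdges \cite{BB08} extends this to groups with $n(G)\ge3$ and $\pr(G)\ge2$. Burdges and Cherlin then proposed that $m(G)\ge 3$ should suffice. This is the Generic Algebraicity Conjecture of \cite{BC08}, and it is our main result.

\begin{GAT}
Let $G$ be a simple $K^*$-group of finite Morley rank and odd type with $m(G)\ge3$. Then $G$ is an algebraic group over an algebraically closed field $k$ of characteristic $\ne2$. If $\pr(G)\le2$, then $G$ is $\PSp_4(k)$ or $\Gtwo(k)$.
\end{GAT}

The closest earlier work is a series of manuscripts by Burdges and Cherlin \cite{BC22}, surveyed in \cite{Ch24}. Under an inductive hypothesis weaker than $K^*$, they determine the components of the centralizers of involutions when $\pr(G)=2$ and $m(G)\ge3$. They identify $\PSp_4$, and they identify $\Gtwo$ outside one exotic configuration in characteristic three, in which a maximal unipotent subgroup is too small. The finite analogue of that configuration is excluded by character theory (see \cite{FW}), and in finite Morley rank it was left open. We eliminate it in Case \ref{case:exotic}. The idea is that the normalizer of an eight-group contains a Frobenius group of order 21, whose elements of order seven can be neither toral nor nontoral. The component structure and the other identifications are due to Burdges and Cherlin. As \cite{BC22} is unpublished, we prove them here in full for $K^*$-groups.

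One would like to drop the hypothesis on the 2-rank altogether. We do not achieve this, but we settle one of the basic problems in 2-rank two.

\begin{FGT}
Let $G$ be a simple group of finite Morley rank and odd type with $\pr(G)=1$. If some four-subgroup of $G$ has finite centralizer, then $G\cong\PSL_2(k)$ for an algebraically closed field $k$.
\end{FGT}

Deloro and Wiscons \cite{DW18,DW20} observed a generically defined projective plane in groups of this kind, and conjectured that it characterizes $\PSL_2$. Our proof linearizes this generic geometry.

By Deloro and Jaligot \cite{DJ}, a nonalgebraic minimal connected simple group of odd type falls into one of three configurations. In $\mathrm{CiBo}_1$ and $\mathrm{CiBo}_3$ the centralizers of involutions are connected and solvable. In $\mathrm{CiBo}_2$ the Pr\"ufer rank is one, and the connected centralizer of an involution $i$ is inverted by another involution commuting with $i$. The Four-Group Theorem excludes $\mathrm{CiBo}_2$. So the classification now stands as follows.

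\begin{status}
A nonalgebraic simple $K^*$-group of finite Morley rank has 2-rank at most two. If it is minimal connected simple, its Sylow 2-subgroups are connected.
\end{status}

The other problems in 2-rank at most two, among them the identification of $\PSL_3$, are not treated here.

\section{Tori, cores and components}

Our general reference is \cite{BN}. Definable means interpretable, and $d(X)$ is the definable hull of $X$. Four-groups and eight-groups are elementary abelian. We write $O(M)$ for the largest definable connected normal subgroup of $M$ without involutions, and $\bar M=M/O(M)$. A \emph{$K$-group} is one whose infinite definable simple sections are all algebraic.

\subsection{Tori and $K$-groups}

A $p$-torus is a divisible abelian $p$-group, and a decent torus is the definable hull of a divisible abelian torsion group. A \emph{$p$-unipotent} group is a definable connected nilpotent $p$-group of bounded exponent.

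\begin{fact}\label{f:tori}
Let $G$ be a connected group of finite Morley rank and $p$ a prime.
\begin{enumerate}[\rm(i)]
\item Maximal $p$-tori are conjugate, as are maximal decent tori. If $D$ is a maximal decent torus, the conjugates of $C^\circ(D)$ cover a generic subset of $G$ \cite{Ch05}.
\item The centralizer of a $p$-torus is connected \cite{AB08}.
\item If $a$ is a $p$-element and $C(a)$ has no nontrivial $p$-unipotent subgroup, then $a$ lies in every maximal $p$-torus of $C(a)$ \cite[\S3]{BC09}.
\item The definable hull of a generic element contains a maximal $p$-torus \cite[Theorem 1]{BC09}.
\end{enumerate}
\end{fact}

Thus, in odd type, a 2-element and a 2-torus which commute lie in a common 2-torus.

\begin{fact}[{\cite[Theorems 5.12, 5.14]{Bo95}, \cite[Fact 3.2]{Bu04}; see also \cite{BC08}}]\label{f:K}
Let $M$ be a connected $K$-group with no nontrivial 2-unipotent subgroup.
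\begin{enumerate}[\rm(i)]
\item $O(M)$ is solvable, and $\bar M=F*E$, where $F$ is divisible abelian and $E$ is a central product of quasisimple algebraic groups in characteristic $\ne 2$.
\item If a four-group $V$ acts definably on $M$, then $M=\gen{C^\circ_M(v):v\in V^\#}$.
\item Let a finite 2-group $P$ act definably on $M$, and let $N$ be a definable $P$-invariant solvable normal subgroup without involutions. Then $C_M(P)$ covers $C_{M/N}(P)$.
\end{enumerate}
\end{fact}

By the chain condition on centralizers, (iii) also holds for a 2-torus $P\le M$.

\begin{fact}\label{f:alg}
The following hold in a structure of finite Morley rank.
\begin{enumerate}[\rm(i)]
\item A definable group of automorphisms of a quasisimple algebraic group consists of products of inner and graph automorphisms \cite[Theorem 8.4]{BN}.
\item A definable perfect central extension of a quasisimple algebraic group is algebraic \cite{AC}.
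\item Proper definable connected subgroups of $\SL_2(k)$ and $\PSL_2(k)$ are solvable \cite{MuP}.
\item An infinite simple definable subgroup of $\GL_n(k)$ which contains an involution is isomorphic to an algebraic group \cite{Po01,BBlin}; see also \cite{DW20}.
\end{enumerate}
\end{fact}

\subsection{Unipotence}

We write $U_p(Y)$ for the subgroup generated by the $p$-unipotent subgroups of $Y$. The group $U_{0,r}(Y)$ is generated by the definable indecomposable abelian subgroups $A$ with $A/J(A)$ torsion-free of rank $r$, where $J(A)$ is the largest proper definable connected subgroup of $A$. The largest $r$ with $U_{0,r}(Y)\neq1$ is $\bar r_0(Y)$, taken to be $0$ if there is none.

\begin{fact}[{\cite{BN,Bu04,Bu06}; see \cite[\S1.3]{Bu09}}]\label{f:U}
Let $Y$ be a connected solvable group of finite Morley rank.
\begin{enumerate}[\rm(i)]
\item $Y'$ and $U_p(Y)$ are nilpotent. Definable surjections carry $U_p(Y)$ and $U_{0,r}(Y)$ onto the corresponding subgroups of the image. If all these subgroups are trivial, $Y$ is a decent torus.
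\item If $Y$ is nilpotent, it is the central product of its maximal decent torus, the $U_p(Y)$, and the $U_{0,r}(Y)$.
\item If $Y$ is nilpotent and is normalized by a nilpotent $U_{0,r}$-group $X$ with $r\ge\bar r_0(Y)$, then $YX$ is nilpotent.
\item Let $Y$ be a nilpotent $U_{0,r}$-group. Then $[Y,v]$ is a $U_{0,r}$-group for every definable involutive automorphism $v$. If $P<Y$ is a $U_{0,r}$-subgroup, then $P<U_{0,r}(N_Y(P))$.
\end{enumerate}
\end{fact}

We also recall that a normal decent torus of a connected group is central.

\subsection{Generation and large components}

In this subsection $G$ is a simple $K^*$-group of odd type with $m(G)\ge3$. For an involution $i$, put $H_i=C^\circ_G(i)$.

\begin{GenT}[{\cite{BC08}}]
$G=\gen{H_v:v\in V^\#}$ for every four-group $V\le G$. Moreover $G$ has no proper weak 2-generated core, and every involution lies in an eight-group.
\end{GenT}

So a subgroup normalized by all three groups $H_v$ is either $1$ or $G$.

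\begin{definition}
Let $\rho$ be the maximum of $\bar r_0(k^*)$ over the base fields $k$ of the components of the groups $\bar H_i$, or $0$ if there are none. A field $k$ is \emph{large} if it has positive characteristic or $\rk k>\rho$. A quasisimple algebraic group is \emph{large} if its base field is. Let $E_i$ be the product of the large components of $H_i$. A connected solvable group $Y$ is \emph{low} if $\bar r_0(Y)\le\rho$ and $U_p(Y)=1$ for all $p$.
\end{definition}

Low groups are closed under extensions and definable connected sections. If $\rho=0$, every field is large. If $\rho>0$, a field with $\bar r_0(k^*)=\rho$ has characteristic zero \cite{Wa01}, and it is large because $k^*$ has torsion. Since the weak 2-generated core is not proper, Burdges' partial balance theorem gives the following.

\begin{fact}[{\cite[Theorem 2.9, Corollary 2.11, Proposition 2.13]{Bu09}}]\label{f:B}
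Let $i$ be an involution. Then $O(H_i)$ is low, $E_i$ covers every large component of $\bar H_i$, and $E_i$ contains every large definable quasisimple subgroup of $H_i$.
\end{fact}

\section{Centralizers of involutions}\label{s:cent}

The Generic Algebraicity Theorem is known when $\pr(G)\ge3$ \cite{Bu09,BBN,BCJ}. So throughout Sections \ref{s:cent} and \ref{s:proof} we assume the following.

\begin{hypothesis}
$G$ is a simple $K^*$-group of finite Morley rank and odd type, with $m(G)\ge3$ and $\pr(G)\le2$.
\end{hypothesis}

\subsection{The Weyl group}

Fix a Sylow 2-subgroup $S$, and put
\[ V=\Omega_1(S^\circ),\qquad C=C(S^\circ),\qquad W=N(S^\circ)/C,\qquad W_V=C_W(V). \]
By Fact \ref{f:tori}, $C$ is connected, $S\cap C=S^\circ$, and every involution is conjugate into $V$. If $\pr(G)=1$, then $|S:S^\circ|\le2$ and $m(G)\le2$. So $\pr(G)=2$, and $W$ is a finite subgroup of $\operatorname{Aut}(S^\circ)=\GL_2(\mathbb Z_2)$. We call its nonscalar involutions \emph{reflections}.

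\begin{lemma}\label{l:W}
\begin{enumerate}[\rm(i)]
\item $V$ lies in an eight-subgroup of $S$. In particular $W_V\neq1$.
\item Either $W_V=\{\pm1\}$, or $W_V$ contains a reflection $r$. In the latter case $\mathbb Z_2^2$ is the direct sum of the eigenlines of $r$, the group $W$ permutes these lines, $W_V\le\{\pm1,\pm r\}$, and $|W|$ divides $8$.
\item Either $-1\in W$ or $W=W_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If an eight-group in $S$ does not contain $V$, its image in $W$ is noncyclic and so contains $-1$. An involution inverting $S^\circ$ generates an eight-group with $V$. This gives (i).

The kernel of reduction modulo 4 is torsion-free, so $W_V$ is elementary abelian. For $r\in W_V$ the projections $(1\pm r)/2$ are integral, and (ii) follows. If $-1\notin W$, then $W_V=\gen r$ is central in $W$. So $W$ fixes both eigenlines, and acts trivially on $V$.
\end{proof}

By Fact \ref{f:K}, $C$ is solvable. Let $M$ be a proper definable connected subgroup containing $C$, with $\bar M=F*E$. The image of $C$ is the product of $F$ and a maximal torus of $E$, and $W(M):=N_M(S^\circ)/C$ is the Weyl group of $E$. If $E$ has Lie rank two, then $F$ has no involutions and so is trivial.

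\subsection{Isolated involutions}

We need a substitute for Glauberman's $Z^*$-theorem. In this subsection, a subgroup is called \emph{invariant} if it is definable, connected, and normalized by $N_0:=N(S^\circ)\cap C(V)$.

\begin{lemma}\label{l:inv}
Let $Y$ be a solvable invariant subgroup.
\begin{enumerate}[\rm(i)]
\item If $M$ is a proper invariant subgroup containing $YC$, then $Y\le O(M)C$.
\item If $Y$ has no involutions, it is low.
\item $U_{0,\rho}(Y)$ is nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Project $YC$ to a simple factor of $\bar M/Z(\bar M)$. The Zariski closure of the image is connected and solvable, and contains the image of $C$, a maximal torus. If it is larger than this torus, it contains a root subgroup. By Lemma \ref{l:W}(iii), some element of $N_0$ acts on $S^\circ$ either as $-1$ or as the reflection in that root. It acts algebraically on the simple factor, so the opposite root subgroup occurs too. This contradicts solvability.

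(ii) For $a\in V^\#$ we have $C^\circ_Y(a)\le O(H_a)C$, and $O(H_a)$ is low. The image of $C^\circ_Y(a)$ in $\bar H_a=F*E$ meets $F$ in a finite group, since $O(\bar H_a)=1$. Modulo $F$ it lies in a torus of $E$, which is low by the choice of $\rho$. So each $C_Y^\circ(a)$ is low. By Fact \ref{f:K}(ii) and (iii), so is each factor of the derived series of $Y$.

(iii) The group $Y'\le O(Y)$ is nilpotent, and low by (ii). So if $A$ is an abelian $U_{0,\rho}$-subgroup of $Y$, then $Y'A$ is nilpotent and normal by Fact \ref{f:U}(iii).
\end{proof}

For a proper invariant subgroup $M\ge C$, put $Y(M)=U_{0,\rho}(O(M)C)$. By the lemma, this is the largest nilpotent invariant $U_{0,\rho}$-subgroup of $M$.

\begin{lemma}\label{l:Ystar}
Suppose that $\rho>0$. Then $U_{0,\rho}(C)\ne1$, and there is a largest nilpotent invariant $U_{0,\rho}$-subgroup $Y^*$ containing $U_{0,\rho}(C)$.
\end{lemma}

\begin{proof}
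The first claim holds because $C$ covers a maximal torus of each component of each $\bar H_a$, $a\in V^\#$. Suppose that $Y_1\ne Y_2$ are maximal subgroups of the stated kind, chosen so that $P=U_{0,\rho}(Y_1\cap Y_2)$ has maximal rank. Then $M=N^\circ(P)$ is proper and invariant, and contains $C$. The group $Y(M)$ contains both groups $U_{0,\rho}(N_{Y_j}(P))>P$. So a maximal subgroup of the stated kind containing $Y(M)$ equals both $Y_1$ and $Y_2$.
\end{proof}

\begin{proposition}\label{p:Z}
Every involution of $G$ commutes with a conjugate other than itself.
\end{proposition}

\begin{proof}
Suppose that $v\in V^\#$ does not, and write $V=\{1,v,u,u'\}$.

\emph{Midpoints.} Let $x,x'\in v^G$ and $D=d(xx')$, an abelian group inverted by $x$. The quotient $D/D^2$ is generated by $xx'$. So if $z\in D$ were an involution, $xz$ would be conjugate to $x$ or $x'$, and would commute with $x$. Hence $D$ is uniquely 2-divisible. It follows that $x$ and $x'$ are conjugate under $D$, and that $xD$ contains exactly one element conjugating $x$ to $x'$. This \emph{midpoint} lies in $v^G$ and is symmetric in $x$ and $x'$.

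\emph{Proper subgroups.} Let $M\ge C$ be proper, definable and connected. If $\bar v$ were not central in $\bar M$, it would act nontrivially on a root $\mathrm{(P)SL}_2$-subgroup, and so would commute with another conjugate $\bar v'$. As torsion lifts, $d(vv')$ would contain an involution. So $\bar v$ is central, and
\[ Q(M):=[M,v]=[O(M),v] \]
is a connected normal subgroup of $M$ without involutions. It is nilpotent, since it lies in $(O(M)C)'$. Also $Q(M)=[Q(M),v]$ and $v^M=v^{Q(M)}$.

\emph{A factorization.} Put $Q=Q(H_u)$ and $Q'=Q(H_{u'})$. As $N(S^\circ)$ fixes $v$, the Frattini argument gives $v^G\cap C(u)=v^{C(u)}=v^Q$. Likewise $v^G\cap C(u')=v^{Q'}$. Let $x\in v^G$. The midpoint of $x$ and $x^u$ commutes with $u$, so it is $v^q$ for some $q\in Q$. Then $x_1=x^{q^{-1}}$ satisfies $x_1^u=x_1^v$, so $x_1\in C(u')$. Thus $v^G=v^{Q'Q}$, and
\[ G=\gen{v,Q,Q'}. \]
If $\rho=0$, the groups $O(H_u)$ and $O(H_{u'})$ are central decent tori, and $Q=Q'=1$. So $\rho>0$. We show that $Q$ normalizes $Y^*$. By symmetry so does $Q'$, and this contradicts simplicity.

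As $Q=[Q,v]$ is low and nilpotent, and its maximal decent torus is central in $H_u$, it is the product of the invariant $U_{0,s}$-groups $K_s=[U_{0,s}(Q),v]$ for $s\le\rho$. We have $K_\rho\le Y(H_u)\le Y^*$. Let $s<\rho$, and let $M$ be any proper invariant subgroup containing $K_sC$. Then $K_s=[K_s,v]\le Q(M)$, and $Q(M)$ is low. So $Q(M)Y(M)$ is nilpotent, and $K_s$ centralizes $Y(M)$, by Fact \ref{f:U}(iii) and (ii).

Taking $M=H_u$, we see that $P=U_{0,\rho}(C_{Y^*}(K_s))$ contains $U_{0,\rho}(C)\neq 1$. Taking $M=N^\circ(P)$, we get $U_{0,\rho}(N_{Y^*}(P))=P$. So $P=Y^*$, and $K_s$ centralizes $Y^*$.
\end{proof}

\subsection{Large components}

Let $\Sigma$ be the set of components of the groups $E_v$, $v\in V^\#$. It is permuted by $W$.

\begin{lemma}\label{l:Sigma}
The components of each $\bar H_v$ have Lie rank one. The set $\Sigma$ is nonempty, and none of its members centralizes $V$.
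\end{lemma}

\begin{proof}
A component of Lie rank two would have $\bar v$ in its center, so it would be $\Sp_4$. By Lemma \ref{l:W}(ii), $H_v$ would then contain a Sylow 2-subgroup of $G$. But $\Sp_4$ has 2-rank two.

If $\Sigma$ is empty, then $\rho=0$, each $\bar H_v$ is abelian, and each $O(H_v)$ is central. So $H_v=C$ for all $v\in V^\#$, against the Generation Theorem.

Suppose that $L\in\Sigma$ centralizes $V$, and let $u\in V^\#$. Then $L\le E_u$. By Fact \ref{f:alg}(iii), each projection of $L$ to a simple factor of $E_u/Z(E_u)$ is trivial or surjective. As $C$ normalizes $L$, it is not a diagonal subgroup. So $L$ is a component of $H_u$ for all three $u$, again a contradiction.
\end{proof}

Let $L\in\Sigma$, and let $v(L)$ be the unique involution of $V$ centralizing $L$. The group $T_L=L\cap C$ is a maximal torus of $L$. It is central in $C$, and $C$ acts on $L$ through $T_L$. The Weyl group of $L$ gives a reflection $r_L\in W$, which inverts $L\cap S^\circ$ and fixes the 2-torus $C^\circ_{S^\circ}(L)\ni v(L)$. So $r_L$ determines $L$. There are two possibilities.
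\begin{itemize}
\item $L\cong\SL_2$, with center $\gen{v(L)}$. Then $r_L$ swaps the other two involutions of $V$.
\item $L\cong\PSL_2$. Then $V=\gen{v(L)}\times(L\cap V)$, and $r_L\in W_V$.
\end{itemize}

The use of an element of order three in the next lemma follows the finite theory of $\Gtwo$.

\begin{lemma}\label{l:three}
Suppose that $W$ contains an element $\omega$ of order three.
\begin{enumerate}[\rm(i)]
\item $W$ is dihedral of order $12$, all involutions of $G$ are conjugate, and some involution $w$ inverts $S^\circ$. Moreover $\bar H_v\cong\SL_2(k)*\SL_2(k')$ with $k$ large, both factors having center $\gen{\bar v}$.
\item If some $L\in\Sigma$ has characteristic $\ne3$, there is a proper definable connected subgroup $M\ge C$, normalized by $w$, with $\bar M$ quasisimple of type $A_2$ or $\Gtwo$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $\omega$ is transitive on $V^\#$ and $W_V=\{\pm1\}$. So each $L\in\Sigma$ is an $\SL_2$, and $W=\gen{r_L,\omega}\times\{\pm1\}$. Lemma \ref{l:W}(i) provides $w$. It normalizes $L$, so it centralizes a nontrivial 2-torus of $L$, and this torus contains $v=v(L)$. By Fact \ref{f:tori}(iii), $w\in H_v$. Thus $-1\in W(H_v)$, and $\bar H_v$ has a second component, with reflection $-r_L$. That component centralizes $\bar L$, so it meets $\bar V$ in $\gen{\bar v}$, and is an $\SL_2$.

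(ii) Let $\Theta$ be the group of elements of order dividing three in the product of the $W$-conjugates of $T_L$. It is finite, nontrivial, central in $C$, and inverted by $w$. Choose $t\in C_\Theta(\omega)^\#$ with $t^{r_L}=t^{\pm1}$. If $r_L$ fixes $t$, then $t$ centralizes $L$. If $r_L$ inverts $t$, then $t\in[C,r_L]\le L$, so $t$ centralizes $C^\circ_{H_v}(L)$, which covers the second component. Put $M=C^\circ(t)$. In either case $W(M)$ contains a reflection and is normalized by $\omega$. So it contains $\omega$.
\end{proof}

\begin{proposition}\label{p:struct}
$W$ is dihedral of order $2h$, its reflections are the $r_L$ for $L\in\Sigma$, and one of the following holds.
\begin{enumerate}[\rm(a)]
\item $h=4$ and $V^\#=\{x,y,z\}$, where $x$ and $y$ are conjugate, $E_x\cong\PSL_2$, and $E_z\cong\SL_2*\SL_2$.
\item $h=6$, all involutions are conjugate, and $C(v)=E_v\cong\SL_2*\SL_2$ for $v\in V^\#$.
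\end{enumerate}
In both cases $C$ is a maximal torus of a subgroup $E_v\cong\SL_2*\SL_2$, and $H_u=E_uC$ for all $u\in V^\#$.
\end{proposition}

Here the centers of the two factors are identified, and their base fields may differ. For the proof we distinguish four cases. In the first three $W$ is a 2-group, so it fixes some $z\in V^\#$. The first two cases are contradictory.

\begin{scase}
$W$ is a 2-group and every member of $\Sigma$ is an $\SL_2$.
\end{scase}

\begin{proof}[Analysis]
Then $v(L)=z$ for all $L\in\Sigma$. So $E_i\neq1$ exactly when $i$ is conjugate to $z$, and no 2-torus contains two such involutions. By Proposition \ref{p:Z}, $z$ commutes with a conjugate $z'\ne z$. If $z'$ normalized a component of $E_z$, it would centralize a 2-torus containing $z$, contrary to Fact \ref{f:tori}(iii).

So $z'$ swaps two components $L$ and $L^{z'}$, and centralizes $J=\{ll^{z'}:l\in L\}\cong\PSL_2$. Let $t\in J$ be an involution. Then $\gen{z',t}$ lies in a 2-torus. The involution $z't$ also swaps the components, so it centralizes a large $\PSL_2$, and is conjugate to $z$. This is a contradiction.
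\end{proof}

\begin{scase}
$W$ is a 2-group and every member of $\Sigma$ is a $\PSL_2$.
\end{scase}

\begin{proof}[Analysis]
Take $L\in\Sigma$. Put $v=v(L)$ and $R=L\cap S^\circ$, and let $t$ be the involution of $R$. Any other $L'\in\Sigma$ has $r_{L'}=-r_L$, so it centralizes $R$ and contains $v$. Hence $E_v=L$, $E_{vt}=1$, and $E_t$ is $1$ or $L'$.

We claim that no conjugate $v'\notin V$ of $v$ centralizes $\gen{v,R}$. Otherwise $v'$ is conjugate into $V$ within $C(R)$, by Fact \ref{f:tori}. As $E_{v'}\neq1$, the pair $(v',v't)$ is conjugate to $(v,vt)$. So $v't$ does not centralize $L$. But $v'$ acts on $L$ as $1$ or $t$. Therefore the four-group $\gen{v,v'}$ centralizes $L$, and $L=E_i$ for each of its involutions $i$. This contradicts the Generation Theorem, and proves the claim.

A group $L'$ would contain such a conjugate, so $E_t=1$ and $v^G\cap V=\{v\}$. Any involution commuting with $v$ has an $L$-conjugate centralizing $R$. So the claim contradicts Proposition \ref{p:Z}.
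\end{proof}

\begin{scase}
$W$ is a 2-group and both types occur in $\Sigma$.
\end{scase}

\begin{proof}[Analysis]
One reflection $r_L$ lies in $W_V$, and another swaps its eigenlines. So $W$ is dihedral of order 8, and each of its reflections comes from $\Sigma$. The two members of type $\SL_2$ have center $\gen z$. The other two centralize the involutions $x$ and $y$ given by the eigenlines. This is (a).
\end{proof}

\begin{scase}
$W$ contains an element of order three.
\end{scase}

\begin{proof}[Analysis]
We use Lemma \ref{l:three}. Suppose that $k'$ is not large. Then $\rho>0$, so $k$ has characteristic zero and $\rk k>\rho$. Take $M$ as in the lemma. The involution $w$ inverts a maximal torus of $\bar M$. So it acts as an outer involution on the subgroup of type $A_2$ generated by the long root subgroups, and centralizes a subgroup $\PSL_2(k'')$.

By Fact \ref{f:K}(iii), $H_w$ has a perfect definable connected subgroup $J$ which is an extension of a solvable group without involutions by $\PSL_2(k'')$. As $J$ contains a four-group, its image in $\bar H_w$ lies in neither factor. By Fact \ref{f:alg}(iii), $J$ maps onto both $\PSL_2(k)$ and $\PSL_2(k')$. So $\rk k'=\rk k''=\rk k>\rho$, a contradiction. Hence both fields are large, and $|\Sigma|=6$.
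\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p:struct}]
Let $E_v\cong\SL_2*\SL_2$. Then $S^\circ\le E_v$ and $H_v=E_vO(H_v)$. The group $O(H_v)$ centralizes $E_v$, so it lies in $C$. Thus $H_v=E_vC$ and $C^\circ(V)=C$. In case (a), the group $C^\circ_{H_x}(E_x)$ centralizes $V$. So $H_x=E_xC$, and likewise for $y$.

Some element of $E_v$ acts on $S^\circ$ as $-1$. It centralizes $O(H_v)$ and inverts every $T_L$. As $O(H_v)$ is connected and acts on $L$ through $T_L$, it centralizes every $L\in\Sigma$. So it is normalized by each $H_u$, and is trivial. Hence $C\le H_v=E_v$. In case (b), the stabilizer of $v$ in $W$ is $W(H_v)$, so $C(v)=H_v$ by the Frattini argument.
\end{proof}

\section{Proof of the Generic Algebraicity Theorem}\label{s:proof}

\subsection{Root subgroups}

From now on we write $T$ for $C$. Each $L\in\Sigma$ has two root subgroups relative to $T_L$. We call these $2h$ groups the \emph{root subgroups} of $G$. The torus $T$ is transitive on the nontrivial elements of each of them. The stabilizer in $W$ of a root subgroup of $L$ is $\gen{-r_L}$. So we may label them as $X_j$, $j\in\mathbb Z/2h\mathbb Z$, in such a way that
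\[ L_j:=\gen{X_j,X_{j+h}}\in\Sigma,\qquad r_j:=r_{L_j}\text{ sends }X_i\text{ to }X_{2j+h-i}. \]
We remain free to add $h$ to all odd labels. When $h=4$, we give the even labels to the groups of type $\SL_2$. Put $v_j=v(L_j)$. This involution inverts every root subgroup outside $H_{v_j}$. If $L_j\cong\SL_2$, then $H_{v_j}=L_j*L_{j+h/2}$.

\begin{lemma}\label{l:root}
A proper definable connected subgroup $M$ normalized by $T$ is generated by $(M\cap T)^\circ$ and root subgroups.
\end{lemma}

\begin{proof}
By Fact \ref{f:K}(ii) we may assume that $M\le H_v=E_vT$. Let $L$ be a component of $E_v$. The group induced on $L$ by $MT$ is a maximal torus, a Borel subgroup, or all of $L/Z(L)$. Accordingly $[MT,T_L]$ is trivial, a root subgroup, or $L$. So $MT$ is generated by $T$ and root subgroups, and the latter lie in $(MT)'\le M$.
\end{proof}

\begin{lemma}\label{l:Q}
Suppose that $L_j\cong\SL_2$, and put $Q_j=O(C^\circ(X_j))$. Then $Q_j$ is nilpotent and meets both $T$ and $L_{j+h/2}$ trivially. It is generated by $X_j$ and the root subgroups outside $H_{v_j}$ which commute with $X_j$.
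\end{lemma}

\begin{proof}
The group $C^\circ(X_j)$ is normalized by $S^\circ$ and does not contain it, so it has Pr\"ufer rank one. Hence it equals $Q_jL_{j+h/2}$, and $v_j$ is central modulo $Q_j$. So the root subgroups of $C^\circ(X_j)$ inverted by $v_j$ lie in $Q_j$. Also $Q_j\cap L_{j+h/2}=1$ and $C_T(X_j)\le L_{j+h/2}$. By Lemma \ref{l:root}, $Q_j$ is generated by root subgroups. Thus $Q_j\le(Q_jT)'$ is nilpotent.
\end{proof}

We reduce the identification of $G$ to the following condition.
\begin{equation}\tag{$\star$}
Q_j\ne X_j\quad\text{for some $j$ with $L_j\cong\SL_2$.}
\end{equation}

\begin{lemma}\label{l:borel}
If $(\star)$ holds, then, for a suitable labelling, any $h$ consecutive root subgroups generate a solvable group with $T$.
\end{lemma}

\begin{proof}
As $W$ is transitive on the sets of $h$ consecutive labels, it suffices to find one such set. We may assume that $Q_0\ne X_0$. If $h=4$, we relabel and apply $r_2$ to get $X_{\pm1}\le Q_0$. Then $Q_0X_2T$ is solvable and contains $X_{-1},\dots,X_2$.

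Let $h=6$. The group $Q_0X_3\le(Q_0X_3T)'$ is nilpotent, so $X_3$ centralizes an infinite subgroup of $Q_0/X_0$. By Lemma \ref{l:root}, there is $X_i\le Q_0$ with $3\nmid i$ and $[X_i,X_3]\le X_0$. As $X_3$ commutes with $v_0$, it normalizes $[X_iX_0,v_0]=X_i$. So $X_i$ commutes with both $X_0$ and $X_3$. One of $i$ and $i-3$ is $\pm1$ or $\pm5$ modulo 12. After relabelling and applying $W$, we may therefore assume that $[X_j,X_{j+1}]=1$ for all $j$.

If $X_{-1}$ and $X_1$ commute, then $Q_1$ contains $X_{-1},\dots,X_3$, and we use $Q_1X_4T$. Otherwise $Y=\gen{X_{-1},X_1}\le Q_0$ is nilpotent and nonabelian. Since $v_0$ inverts $X_{\pm1}$, it centralizes $Y'/[Y',Y]$. So $C^\circ_Y(v_0)\ne1$, and $X_0\le Y$ by Lemmas \ref{l:root} and \ref{l:Q}. Now $X_2$ commutes with $X_1$, and with $X_{-1}\le L_5$. Hence it commutes with $X_0$. So $Q_0$ contains $X_{-2},\dots,X_2$, and we use $Q_0X_3T$.
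\end{proof}

\begin{proposition}\label{p:ident}
If $(\star)$ holds, then $G$ is $\PSp_4(k)$ or $\Gtwo(k)$.
\end{proposition}

\begin{proof}
For $i\le l<i+h$, put $Y_{i,l}=\gen{X_i,\dots,X_l}$. By Lemma \ref{l:borel}, the group $Y_{i,l}=[Y_{i,l},T]$ is nilpotent. It lies in $Y_{i,i+h-1}$ and $Y_{l-h+1,l}$, neither of which contains opposite root subgroups. So it contains no root subgroups other than $X_i,\dots,X_l$. An element of $T\cap Y_{i,i+h-1}$ acts nilpotently, hence trivially, on $h$ consecutive root subgroups. So it centralizes $\gen\Sigma=G$. Thus $T\cap Y_{i,l}=1$.

For $i<l$, the normalizer condition and Lemma \ref{l:root} now show that $Y_{i+1,l}$ and $Y_{i,l-1}$ are normal in $Y_{i,l}$. Hence
\[ [X_i,X_l]\le(Y_{i+1,l}\cap Y_{i,l-1})^\circ=\gen{X_j:i<j<l}. \]
This is the commutator axiom for a system of root group data \cite[Chapter 7]{AbBr}. The other axioms hold because $L_j$ is $\mathrm{(P)SL}_2$, its Weyl elements act on the root subgroups as $r_j$, the group $Y_{1,h}$ contains no negative root subgroup, and the root subgroups generate $G$. So $G$ has a definable spherical Moufang $BN$-pair of rank two.

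By \cite{KTV}, an infinite simple group of finite Morley rank with such a $BN$-pair is $\PSL_3$, $\PSp_4$ or $\Gtwo$ over an algebraically closed field. The characteristic is not two as $G$ has odd type, and then $\PSL_3$ has 2-rank two.
\end{proof}

\subsection{Commuting root subgroups}

It remains to prove $(\star)$.

\begin{scase}
$h=4$.
\end{scase}

\begin{proof}[Analysis]
Let $s\in L_1$ be an involution representing $r_1$. It is conjugate to $v_1$, and it swaps $L_0$ and $L_2$. So $E_s=\{ll^s:l\in L_0\}$. The maximal unipotent subgroup $\{aa^s:a\in X_0\}$ of $E_s$ is centralized by $X_0\not\le H_s$. By conjugacy, $C^\circ(X_1)\not\le H_{v_1}$. So $X_1$ commutes with a root subgroup $X_i\not\le L_1$.

Suppose that $i$ is odd. Applying $r_3$ and $r_1$, we get $[L_1,L_3]=1$. Then $L_3=E_s$ centralizes $z$, which is false. So $i$ is even, and $X_1\le Q_i$.
\end{proof}

\begin{scase}
$h=6$, and some member of $\Sigma$ has characteristic $\neq3$.
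\end{scase}

\begin{proof}[Analysis]
Take $M$ as in Lemma \ref{l:three}(ii). As $w$ swaps opposite root subgroups, $O(M)$ contains none. So $O(M)\le T$. The normal subgroup $C_M(O(M))$ contains $T$, hence all root subgroups of $M$. Thus $O(M)$ is central, and $M'$ is algebraic of type $A_2$ or $\Gtwo$.

By Lemma \ref{l:root}, a long root subgroup of $M'$ relative to $M'\cap T$ is some $X_j$. It centralizes a nonabelian connected nilpotent group. But $C^\circ_{H_{v_j}}(X_j)=X_j\times L_{j+3}$ contains no such group. So $Q_j\ne X_j$.
\end{proof}

\begin{scase}\label{case:exotic}
$h=6$, and every member of $\Sigma$ has characteristic three.
\end{scase}

Assume that $(\star)$ fails. This is the exotic configuration. The next two lemmas produce an element of order seven, and the two after them show that it cannot exist.

\begin{lemma}\label{l:Cu}
Let $U=X_0X_3$ and $u\in U\setminus(X_0\cup X_3)$. Then $C(u)=U\times\gen{v_0}$.
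\end{lemma}

\begin{proof}
Put $v=v_0$. If a root subgroup $X$ outside $H_v$ normalized $U$, then $X=[X,v]$ would centralize $U$, because $v$ does. As $(\star)$ fails, Lemma \ref{l:root} gives $N^\circ(U)=UT$. This group has center $\gen v$, so $N(U)\le C(v)$.

Let $K=C(u)$. Computing in $C(v)$, we find $C_K(v)=U\times\gen v$. So $\gen v$ is a Sylow 2-subgroup of $K$, and $K^\circ$ is solvable by Fact \ref{f:K}(i). In the nilpotent group $U_3(K^\circ)$, the connected normalizer of $U$ is $U$. So $U=U_3(K^\circ)$, and $K\le N(U)\le C(v)$.
\end{proof}

\begin{lemma}\label{l:21}
There is a Frobenius group $\gen y\rtimes\gen\sigma\le G$ of order $21$ such that $C(\sigma)$ is conjugate to $U\times\gen{v_0}$, and the unique involution $a$ of $C(\sigma)$ does not normalize $\gen y$.
\end{lemma}

\begin{proof}
Let $A$ be an eight-group and $a\in A^\#$. Each factor $\SL_2$ of $C(a)$ has $a$ as its only involution. So, in $C(a)/\gen a=\PSL_2\times\PSL_2$, the group $A/\gen a$ is the graph of an isomorphism between four-subgroups of the two factors. It follows that $C(A)$ is a finite 2-group, and that some element of order three in $C(a)$ normalizes $A$ and acts nontrivially on it.

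This holds for all $a$, and each such element has orbits of sizes $1,3,3$ on $A^\#$. A proper orbit of $N(A)$ on $A^\#$ would thus have size congruent to both 0 and 1 modulo 3. So $N(A)$ is transitive, and $N(A)/C(A)\le\GL_3(2)$ has order divisible by 21. It therefore contains a Frobenius group of order 21, which lifts to $\gen y\rtimes\gen\sigma\le N(A)$ by the Schur--Zassenhaus theorem.

Let $a\in A^\#$ be fixed by $\sigma$. As $\sigma$ acts nontrivially on $A/\gen a$, it projects nontrivially to both factors of $C(a)/\gen a$. It is unipotent, as the characteristic is three. So Lemma \ref{l:Cu} applies to a conjugate of $\sigma$. Finally, if $a$ normalized $\gen y$, then $[a,y]\in A\cap\gen y=1$. But $y$ is transitive on $A^\#$.
\end{proof}

\begin{lemma}\label{l:nottoral}
The element $y$ lies in no conjugate of $T$.
\end{lemma}

\begin{proof}
Suppose, after conjugating, that $y\in T$. By the Frattini argument in $N(\gen y)$, some element of $W$ acts on $\gen y$ as $\sigma$ does. So the subgroup $\gen\omega$ of order three in $W$ normalizes $\gen y$ and does not centralize it.

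If $y$ centralized some $X_j$, it would centralize $L_j$, hence its $\omega$-conjugate $L_{j+2}$. Then $y$ would be fixed by $r_jr_{j+2}$, which generates $\gen\omega$. So $C^\circ(y)=T$ by Lemma \ref{l:root}, and $\sigma$ normalizes $T$.

The coset $Tw$ consists of involutions inverting $T$, and it is $\sigma$-invariant. As $T$ is uniquely 3-divisible, $\sigma$ fixes a point of this coset, namely the barycenter of any of its orbits. That point must be $a$. So $a$ inverts $y$, contrary to Lemma \ref{l:21}.
\end{proof}

A maximal decent torus containing $S^\circ$ lies in $T$. So every $p$-torus of $G$ is conjugate into $T$, and the conjugates of $T$ cover a generic subset of $G$. By Lemma \ref{l:nottoral} and Fact \ref{f:tori}(iii), we have $U_7(C(y))\neq1$. The next lemma therefore gives a contradiction.

\begin{lemma}
$U_7(C(y))=1$.
\end{lemma}

\begin{proof}
Centralizers of involutions contain no nontrivial 7-unipotent subgroup. So, by Fact \ref{f:K}(ii), no four-group normalizes one.

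As $T$ has no 3-torsion, $G$ has no nontrivial 3-torus. So if $M<G$ is definable and connected, the components of $\bar M$ have characteristic three. Hence $U_7(M)\le O(M)$ is 7-unipotent. The argument of Lemma \ref{l:Ystar} now shows that each nontrivial 7-unipotent subgroup of $G$ lies in a unique maximal one.

Suppose that $U_7(C(y))\neq1$, and let $P$ be the maximal 7-unipotent subgroup containing it. Then $\sigma$ normalizes $P$ and $B:=N^\circ(P)$.

\emph{$C_B(\sigma)$ is finite.} Otherwise $C^\circ_B(\sigma)$ is a nontrivial 3-unipotent subgroup of $C(a)$. It centralizes $P$, by Fact \ref{f:U}(i). Let $u\ne1$ lie in it. By Lemma \ref{l:Cu}, $u$ lies in one factor of $C(a)$. So the other factor $L$ normalizes $U_7(C(u))\ge P$. Being generated by 3-unipotent subgroups, $L$ centralizes $P$. This is impossible, as $a\in L$.

It follows that $\{b^{-1}b^\sigma:b\in B\}$ is generic in $B$. So $\sigma$ has finite centralizer in every definable $\sigma$-invariant quotient of $B$. There are at most two components in $\bar B$, of Lie rank at most two, and $\sigma$ would act on each as an inner automorphism. So there are none, and $B$ is solvable.

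\emph{$C_P(B)$ is infinite.} Let $P_0=(P\cap Z(F^\circ(B)))^\circ\neq1$, where $F(B)$ is the Fitting subgroup. The group $B_0=B/C_B(P_0)$ is abelian, and $b\mapsto b^{-1}b^\sigma$ is surjective on it. So every element of $\sigma B_0$ is conjugate to $\sigma$. We compute in $\operatorname{End}(P_0)$. As $\sigma$ has finitely many fixed points, $1+\sigma+\sigma^{-1}=0$. Hence $\sigma b+b^{-1}\sigma^{-1}=\sigma+\sigma^{-1}$ for all $b\in B_0$, that is,
\[ \sigma(b-1)\sigma=1-b^{-1}. \]
The right side commutes with each $c\in B_0$. This gives
\[ (b-1)(\sigma c\sigma^{-1}-\sigma^{-1}c\sigma)=0. \]
The quotient of $\sigma c\sigma^{-1}$ by $\sigma^{-1}c\sigma$ ranges over $B_0$. So $(b-1)(b'-1)=0$ for all $b,b'\in B_0$, and $C_{P_0}(B)$ is infinite.

\emph{Conclusion.} For $b\in B^\#$ we have $1\ne C^\circ_P(B)\le U_7(C(b))$. So $P$ is the unique maximal 7-unipotent subgroup containing $U_7(C(b))$. Therefore $B\cap B^g=1$ for $g\notin N(P)$. As $B=N^\circ(P)$, the conjugates of $B$ cover a generic subset of $G$. So some $b\in B^\#$ lies in a conjugate of $T$. Then a four-group normalizes $U_7(C(b))\neq1$, a contradiction.
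\end{proof}

Thus $(\star)$ holds in every case, and the Generic Algebraicity Theorem follows from Proposition \ref{p:ident}.

\section{Proof of the Four-Group Theorem}

This section is independent of Sections \ref{s:cent} and \ref{s:proof}, and its notation starts afresh.

\begin{hypothesis}
$G$ is a simple group of finite Morley rank and odd type, $\pr(G)=1$, and some four-subgroup has finite centralizer.
\end{hypothesis}

We view $G$ as a projective 3-space, as Nesin did for bad groups \cite{Ne}, with the involutions as the plane at infinity. Here the incidence axioms hold only generically. That is enough to construct the group of dilations in the manner of Artin \cite{Ar}, and the translations then yield a linear representation of $G$.

We may assume that $G$ is saturated. A tuple of elements of $G$ and of its set of involutions $I$ is \emph{generic} if its entries are independent and generic in these sets.

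\subsection{Lines and planes}

By Fact \ref{f:tori}, $I$ is a single conjugacy class. Moreover the given four-group has the form $\gen{i,w}$, where $w$ inverts a maximal 2-torus $S^\circ$ containing $i$. The involution $w$ has finite centralizer in $T_i:=C^\circ(i)$, so it inverts $T_i$. Hence $T_i=C(S^\circ)$ is abelian, and $C(i)=T_i\rtimes\gen w$. The involutions $\neq i$ commuting with $i$ form the coset $i^\perp:=T_iw$. Every four-group is self-centralizing. Put $n=\rk T_i$.

Call $x\in G$ \emph{regular} if $x^2\ne1$ and $d(x)$ contains an involution $k$. Then $x\in T_k$, and $k=k(x)$ is the only involution with this property. The involutions inverting $x$ are those of $k^\perp$. If $x$ is generic, then $x$ and $x^2$ are regular by Fact \ref{f:tori}(iv). Comparing ranks, the generic elements of $G$ are the generic elements of $T_k$ over $k$, for $k$ generic.

We note that
\begin{equation}\label{e:TI}
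T_k\cap T_l=1\quad\text{if $k,l\in I$ and $kl$ is regular.}
\end{equation}
Indeed, an element of the intersection centralizes the involution of $d(kl)$, which inverts $T_k$ and $T_l$. So it lies in $\gen k\cap\gen l$.

The following rank formula is known in this setting \cite{DJ,DW20}. The argument comes from \cite{BBC}.

\begin{lemma}\label{l:rank}
$\rk I=2n$ and $\rk G=3n$. If $(j,j')\in I^2$ is generic, then $jj'$ is generic, and $k(jj')$ is the only point of $j^\perp\cap j'^\perp$.
\end{lemma}

\begin{proof}
For $x$ generic and $j$ generic in $k(x)^\perp$ over $x$, the pair $(j,jx)\in I^2$ has rank $\rk I+2n$. So $\rk I\ge2n$, and generic involutions do not commute.

Let $g$ be generic over $i,w$, and suppose that $d(i^gi)$ has no involution. Let $s(g)$ be the square root of $i^gi$ in this group. It is definable from $i$ and $i^g$. Then $\zeta(g)=gs(g)$ lies in $C(i)$, and $\zeta(wg)=w\zeta(g)$. So $\zeta(g)$ and $\zeta(wg)$ lie in different cosets of $T_i$, although $g$ and $wg$ have the same type over $i,w$.

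Hence a generic pair $(j,j')$ has regular product, and lies on $k^\perp$ exactly for $k=k(jj')$. So $2\rk I\le\rk I+2n$, and the pair $(j,jx)$ above is generic.
\end{proof}

A \emph{line} is a coset $xT_k$, and a \emph{plane} is a translate $gI$. If $x^{-1}y$ is regular, then $x$ and $y$ lie on a unique line $\ell(x,y)$. Any plane $gI$ containing them contains this line, because $g^{-1}x$ inverts $x^{-1}y$. Similarly,
\begin{equation}\label{e:planes}
gI\cap g'I=g\,k(g^{-1}g')^\perp\ \text{ if $g^{-1}g'$ is regular},\qquad jI\cap I=j^\perp\ \text{ if $j\in I$.}
\end{equation}
A tuple of elements of $G$ is \emph{in general position} if some left translate of it is generic.

\begin{lemma}\label{l:geom}
\begin{enumerate}[\rm(i)]
\item If $(x,y)\in G^2$ is generic, then $\ell(x,y)$ contains a unique involution $p=\infty(x,y)$. The pair $(x,p)$ is generic, and $y$ is generic on $\ell(x,p)=\ell(x,y)$ over it.
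\item Let $(a,b,c)$ be in general position. Then $\ell(a,b)\cap\ell(a,c)=\{a\}$, and the three points lie on a unique plane $\pi(a,b,c)=ajI$, where $j$ is the point of $k(a^{-1}b)^\perp\cap k(a^{-1}c)^\perp$.
\item If $(a,b,c,c')$ is in general position, then $\pi(a,b,c)\cap\pi(a,b,c')=\ell(a,b)$.
\item For generic $(a,b,x,y)\in G^4$, the point $\infty(x,y)$ is a definable function of $\infty(a,x)$, $\infty(a,y)$, $\infty(b,x)$ and $\infty(b,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(p,k)\in I^2$ be generic. If $t\in T_k$ and $pt\in I$, then $p$ inverts $t$, so $t\in T_k\cap T_{k^p}$. As $kk^p=(kp)^2$ is regular, $t=1$ by \eqref{e:TI}. So $pT_k\cap I=\{p\}$. Now two independent generic points of $pT_k$ determine $p$ and $k$. They therefore form a pair of rank $6n$, which is the generic pair. The remaining claims follow by counting ranks.

(ii) The pair $(k(a^{-1}b),k(a^{-1}c))$ is generic, so the first claim follows from \eqref{e:TI}. The three points lie on $gI$ exactly when $g^{-1}a$ is an involution inverting $a^{-1}b$ and $a^{-1}c$. So Lemma \ref{l:rank} applies.

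(iii) Let the planes be $ajI$ and $aj'I$, and put $k=k(a^{-1}b)$. The involution $k(a^{-1}c)\in j^\perp$ has rank $2n$ over $k$, so $j$ has rank $n$ over $k$. Thus $j$ and $j'$ are independent generic points of $k^\perp$, and $jj'$ is regular. By \eqref{e:planes} the intersection is a line, and it contains $a$ and $b$.

(iv) By \eqref{e:planes}, $\pi(x,y,a)\cap I$ has the form $k^\perp$. It contains the generic pair $(\infty(a,x),\infty(a,y))$, which therefore determines it. The same holds for $b$. By (iii), these two lines meet only in $\infty(x,y)$.
\end{proof}

\subsection{Dilations}

A \emph{dilation} is a definable bijection $\varphi$ between generic subsets of $G$ such that $\infty(\varphi x,\varphi y)=\infty(x,y)$ whenever $(x,y)$ is generic over $\varphi$. Here ``over $\varphi$'' means over parameters defining it. We identify dilations which agree generically. They form a group $\Delta$. If $(a,b,x)$ is generic over $\varphi$, and $a'=\varphi a$, $b'=\varphi b$, then
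\begin{equation}\label{e:dil}
\{\varphi x\}=\ell(a',\infty(a,x))\cap\ell(b',\infty(b,x)).
\end{equation}
So all dilations belong to one definable family. By definability of rank, $\Delta$ is a definable group. Conjugation preserves $I$ and the set of lines, so $G$ acts definably on $\Delta$.

\begin{lemma}\label{l:exist}
Let $(a,b)$ and $(a',b')$ each be generic in $G^2$, with $\infty(a,b)=\infty(a',b')$. Then \eqref{e:dil} defines a dilation $\varphi$, and $(a',b')$ is determined by $(\varphi,a,b)$.
\end{lemma}

\begin{proof}
Let $x$ be generic over $e=(a,b,a',b')$. Put $p=\infty(a,b)$, $q=\infty(a,x)$ and $r=\infty(b,x)$. As $(a,b,q,r)$ determines $x$, we have $\rk(q,r/e)=3n$. On the other hand $r$ lies on the line $\pi(a,b,x)\cap I$, which is determined by $p$ and $q$. So $\rk(q,r/p)\le3n$, and $(q,r)$ is independent from $e$ over $p$.

The pairs $(a,b)$ and $(a',b')$ have the same type over $p$, and this type is stationary by Lemma \ref{l:geom}(i). So they have the same type over $(p,q,r)$. Hence there is a unique $x'$ with $(a',b',x')$ generic, $\infty(a',x')=q$ and $\infty(b',x')=r$. The points $x$ and $x'$ are interdefinable over $e$, so $\varphi\colon x\mapsto x'$ is generically bijective. It is a dilation by Lemma \ref{l:geom}(iv).

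Finally, for $(x,y)$ generic over $e$, the point $a'$ is the intersection of $\ell(\varphi x,\infty(a,x))$ and $\ell(\varphi y,\infty(a,y))$. The point $b'$ is recovered likewise.
\end{proof}

For $o\in G$, let $\Delta_o$ be the definable subgroup of those $\varphi\in\Delta$ such that $\varphi x\in\ell(o,x)$ for $x$ generic over $(\varphi,o)$.

\begin{lemma}\label{l:central}
If $o=1$ or $o\in I$, then $\rk\Delta_o\ge n$.
\end{lemma}

\begin{proof}
If $o\in I$, we may conjugate and assume it generic. Take $(a,b)$ generic over $o$, and put $e=(o,\ell(o,a),\ell(o,b),\infty(a,b))$. Over $o$, the two lines have rank $4n$ and determine $\pi(o,a,b)$. By \eqref{e:planes} this plane meets $I$ in a line, which contains $\infty(a,b)$. So $\rk(e/o)\le5n$, and $\rk(a,b/e)\ge n$.

Let $(a',b')$ be an independent realization of the type of $(a,b)$ over $e$. The dilation $\varphi$ given by Lemma \ref{l:exist} has rank at least $n$ over $o$. Let $x$ be generic over all these data. The plane $\pi(o,x,a)$ contains $a'$ and $\infty(a,x)$, so it contains $\varphi x$. So does $\pi(o,x,b)$. By Lemma \ref{l:geom}(iii), $\varphi\in\Delta_o$.
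\end{proof}

Put $\Lambda=\Delta_1^\circ$ and $\mathcal T=\gen{\Delta_p^\circ:p\in I}$. These play the roles of homotheties and translations. By Lemma \ref{l:geom}(i) and (ii), if $(p,q,x)\in I^2\times G$ is generic, then any two of the lines $\ell(1,x)$, $\ell(p,x)$, $\ell(q,x)$ meet only in $x$. Hence
\begin{equation}\label{e:disj}
\Delta_p\cap\Delta_q=\Delta_p\cap\Delta_1=1\quad\text{for generic $(p,q)\in I^2$.}
\end{equation}

\begin{lemma}\label{l:trans}
Let $p\in I$.
\begin{enumerate}[\rm(i)]
\item $\Delta^\circ$ normalizes $\Delta_p$, and $\mathcal T$ is abelian.
\item $G$ centralizes $\Lambda$.
\item $C_{\Delta_p}(\Lambda)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugacy we may assume that $p$ is generic.

(i) Take $\psi\in\Delta^\circ$ generic, with parameters independent from $p$, and let $\tau\in\Delta_p$. Let $x$ be generic over these data, and let $y$ be generic on $\ell(p,x)=\ell(p,\tau x)$ over all of them. Both $(x,y)$ and $(\tau x,y)$ are generic over $\psi$, with point at infinity $p$. So $\psi x$ and $\psi\tau x$ lie on $\ell(p,\psi y)$, and $\psi\tau\psi^{-1}\in\Delta_p$. Hence $\Delta^\circ$ normalizes $\Delta_p$.

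By \eqref{e:disj}, $\Delta_p^\circ$ now centralizes $\Delta_q^\circ$ for a generic set of $q$. There is a smallest definable subgroup containing $\Delta^\circ_q$ for a generic set of $q$. It is $G$-invariant, so it contains $\mathcal T$. Thus $\Delta_p^\circ$ centralizes $\mathcal T$.

(ii) Let $\lambda\in\Lambda$, and let $(g,x)$ be generic over $\lambda$. Then
\begin{equation}\label{e:hom}
\{\lambda x\}=\ell(1,x)\cap\ell(\lambda g,\infty(g,x)).
\end{equation}
The point $\lambda g\in T_{k(g)}$ commutes with $g$. So \eqref{e:hom} gives $\lambda(x^g)=(\lambda x)^g$. Thus the stabilizer of $\lambda$ in $G$ is generic, and equals $G$.

(iii) Let $\tau\in C_{\Delta_p}(\Lambda)$. Take $\lambda\in\Lambda$ generic, and $(x,y)$ generic over $\tau,\lambda$. By \eqref{e:hom}, $\lambda$ is determined by $(x,\lambda x)$. As $\rk\Lambda\ge n$, the points $x$ and $\lambda x$ are independent and generic on $\ell(1,x)$ over $(k(x),y)$.

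Write $\pi(1,x,y)=jI$, and put $q=\infty(x,y)$ and $q'=\infty(\lambda x,y)$. Over $(k(x),y)$, these points of $j^\perp$ determine $x$ and $\lambda x$. So they are independent and generic on $j^\perp$. Hence $qq'$ is regular, and $j=k(qq')$.

The plane $\pi(1,\tau x,\tau y)=j'I$ contains $\lambda\tau x=\tau\lambda x$. So it contains $\infty(\tau x,\tau y)=q$ and $\infty(\tau\lambda x,\tau y)=q'$. Therefore $j'=j$, and $\tau x\in\pi(1,x,y)$. Two independent choices of $y$ give $\tau x\in\ell(1,x)$, by Lemma \ref{l:geom}(iii). So $\tau\in\Delta_p\cap\Delta_1=1$.
\end{proof}

\subsection{Linearization}

We finish with a standard form of Schur's lemma (compare \cite{MP}). By Lemmas \ref{l:central} and \ref{l:trans}(i), we may choose a minimal infinite definable $\Lambda$-invariant subgroup $A$ of some $\Delta_p^\circ$. A finite $\Lambda$-invariant subgroup of $A$ is centralized by $\Lambda$, hence trivial. So the definable $\Lambda$-endomorphisms of $A$ form a division ring $D$.

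Let $M\le\mathcal T$ be the sum of the $G$-conjugates of $A$. As $G$ centralizes $\Lambda$, these are isomorphic $\Lambda$-modules, and $M\cong A^e$ definably for some $e$. The action of $G$ on $M$ is nontrivial by \eqref{e:disj}. So $G$ embeds in $\GL_e(D)$, and its matrix entries form an infinite definable family in $D$.

Evaluation at a nonzero point embeds $D$ in $A$. So there is a definable family $X\subseteq D$ of maximal rank, and it is infinite. For $\delta\in D$, the map $(x,y)\mapsto x+\delta y$ cannot be injective on $X^2$. Thus $\delta=(x-x')(y'-y)^{-1}$ for some $x,x',y,y'\in X$. So $D$ is an infinite definable division ring, and hence an algebraically closed field \cite{BN}.

By Fact \ref{f:alg}(iv), $G$ is algebraic. As it has odd type and Pr\"ufer rank one, it is $\PSL_2$. This proves the Four-Group Theorem.

\end{document}
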